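# Rationally connected manifolds with generically ample cotangent bundle, and the converse of Yau's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every rationally connected projective manifold of dimension at least three is birational to a projective manifold $X$ whose cotangent bundle is generically ample for every polarization. Such an $X$ has no Kähler metric of semipositive holomorphic sectional curvature, and neither does any product $X\times Y$. Thus the converse of Yau's conjecture and the converse of Miyaoka's generic semipositivity theorem both fail in every rationally connected birational class of dimension at least three, including that of $\mathbb P^3$. The main tool is a construction of smooth birational models whose whole Kähler cone lies arbitrarily close to one prescribed ray.

## 1. Introduction

### Previous results

Write HSC for holomorphic sectional curvature. Yau conjectured that a compact Kähler manifold with $\mathrm{HSC}>0$ is projective and rationally connected. This was proved by Heier–Wong [HW] for projective manifolds and by Yang [Ya1] in general. Matsumura [Ma1, Ma2], using work of Zhang–Zhang [ZZ] in the Kähler case, showed that a compact Kähler manifold with $\mathrm{HSC}\ge0$ is a locally constant fibration over a finite étale quotient of a torus, with rationally connected fibre. What remains of the classification is the converse problem: *which rationally connected manifolds carry such a metric?*

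There is substantial evidence that all of them might. Extending Hitchin's work [Hi], S. Zhang [Zh] constructed Kähler metrics with $\mathrm{HSC}>0$ on all projective toric manifolds and their iterated point blow-ups. So a surface is rational if and only if it has such a metric. In every dimension, two consequences of $\mathrm{HSC}>0$ characterize rational connectedness: mean curvature positivity of the tangent bundle (Li–Zhang–Zhang [LZZ]) and its uniform RC-positivity (Qing–Sun–Zhou [QSZ]).

The problem has an older algebraic counterpart. A vector bundle on a projective $n$-fold is *generically nef* (resp. *generically ample*) if, for all ample divisors $H_1,\dots,H_{n-1}$, it is nef (resp. ample) on a general complete intersection of suitable high multiples of the $H_i$. Miyaoka [Mi] proved that $\Omega_X$ is generically nef if $X$ is not uniruled. Campana and Păun call the converse "an open delicate problem" [CP, §2]. Peternell asked whether generic nefness of $K_X$ alone forces $K_X$ to be pseudoeffective [Pe, Question 3.5].

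The strongest previous result in the negative direction is due to Sha and Wang [SW]. For every $n\ge3$ they constructed a uniruled projective $n$-fold on which every Kähler metric has negative total scalar curvature, that is, $K_X\cdot\omega^{n-1}>0$ for every Kähler class $\omega$. This disproved a conjecture of Yang [Ya2].

### New results

**Theorem A.** *Let $V_0$ be any rationally connected projective manifold of dimension $n\ge3$, and let $\kappa>0$. There is a projective manifold $X$ birational to $V_0$ such that*
$$
c_1(Q)\cdot\omega_1\cdots\omega_{n-1}\ \ge\ \kappa\,\operatorname{rk}Q\,\prod_{i=1}^{n-1}(\omega_i^n)^{1/n}\tag{1}
$$
*for every nonzero torsion-free quotient $Q$ of $\Omega_X$ and all Kähler classes $\omega_1,\dots,\omega_{n-1}$. Consequently:*

1. *$\Omega_X$ and $K_X$ are generically ample.*
2. *Every Kähler metric on $X$ has negative total scalar curvature.*
3. *$X$ has no Kähler metric with $\mathrm{HSC}\ge0$. Neither does $X\times Y$, for any compact Kähler manifold $Y$.*

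The existence of some uniruled manifold with property 2 is the theorem of Sha–Wang. Theorem A goes beyond it in two ways. It applies to *every* rationally connected birational class. It also controls *all quotients* of $\Omega_X$ for *all mixed* polarizations, which is what the converse of Miyaoka's theorem requires. By [Zh], the hypothesis $n\geq3$ is sharp.

Theorem A comes from a general statement about Kähler cones. Write $D\preceq D'$ if $D'-D$ is pseudoeffective.

**Theorem B.** *Let $V$ be a rationally connected projective manifold of dimension $n\ge3$, let $A$ be a nef and big real divisor class on $V$, and let $0<\delta<1$. There are projective manifolds $U,X$ and birational morphisms*
$$X\xleftarrow{\ p\ }U\xrightarrow{\ q\ }V$$
*such that every Kähler class $\omega$ on $X$ satisfies, after multiplication by a positive constant,*
$$(1-\delta)\,q^*A\ \preceq\ p^*\omega\ \preceq\ (1+\delta)\,q^*A .$$

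So one can pass from a single polarization on $V$ to all polarizations on $X$.

The assertion about products needs an obstruction finer than scalar curvature.

**Theorem C.** *Let $(M,\omega)$ be a compact connected Kähler $m$-fold with $\mathrm{HSC}\ge0$. Then $c_1(Q)\cdot[\omega]^{m-1}\ge0$ for every nonzero torsion-free quotient $Q$ of $T_M$. The inequality is strict if HSC is positive in all directions at some point.*

The positivity in [LZZ] is measured with an auxiliary Hermitian metric. In Theorem C it is measured with the given Kähler class.

**Corollary D.** *For every $n\ge3$ there is a smooth projective rational $n$-fold with no Kähler metric of $\mathrm{HSC}\ge0$. For $n\ge4$ it can be chosen to have a Kähler metric of positive scalar curvature.*

*Proof.* Apply Theorem A to $\mathbb P^3$ and take $X\times\mathbb P^{n-3}$. For $n\ge4$, shrinking the Fubini–Study factor of a product metric makes the scalar curvature positive. ∎

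Our construction uses an inverse flip, and the resulting manifolds are not Fano. We do not decide whether every Fano manifold admits $\mathrm{HSC}>0$, nor Yau's question [Yau, Problem 67] whether blowing up preserves this property.

### Method

To prove Theorem B we put a very free rational curve $\Gamma$ in a complete intersection curve $\Gamma\cup Z$, blow up $Z$, perform an inverse flip of $\Gamma$, and resolve the result. The flip reverses the inequality that $\Gamma$ imposes on Kähler classes. Since $[\Gamma]$ is interior to the cone of curves of $V$, this one reversed inequality confines the whole Kähler cone.

Flips of the kind used here go back to Francia [Fr]. Blowing up a space curve and then modifying its multisecant lines is familiar from Sarkisov links; see [BL].

## 2. Preliminaries

We work over $\mathbb C$, and $N^1$, $N_1$ denote the real spaces of numerical classes. A rationally connected manifold has $h^{1,0}=h^{2,0}=0$, so its Kähler cone is its ample cone.

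If $P_i\preceq P_i'$ are nef classes on a projective $n$-fold, then replacing one factor at a time gives
$$P_1\cdots P_n\le P_1'\cdots P_n'.\tag{2}$$

A map $f:\mathbb P^1\to V$ is *very free* if $f^*T_V$ is ample. We use three standard facts [Ko, II.3 and IV.3].

- A rationally connected manifold has very free curves.
- In dimension at least three, a general deformation of a very free curve is an embedding and avoids any given closed subset of codimension at least two.
- The deformations of a very free curve through any fixed point of it sweep out a dense subset.

**Lemma 2.1.** *The class of a smooth very free rational curve $\Gamma\subset V$ is interior to $\overline{NE}(V)$.*

*Proof.* We use the multiplicity argument of Campana and Kollár–Miyaoka–Mori. Let $L$ be an ample divisor and $x\in\Gamma$. A nonzero section of $kL$ is nonzero on some deformation of $\Gamma$ through $x$, so it vanishes at $x$ to order at most $kL\cdot\Gamma$. Counting jets gives $L^n\le(L\cdot\Gamma)^n$. By homogeneity and continuity this holds for all nef classes.

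Let $D$ be nef with $D\cdot\Gamma=0$, and let $H$ be ample. For all $t>0$,
$$nt\,D\cdot H^{n-1}\le(tD+H)^n\le(H\cdot\Gamma)^n .$$
Hence $D\cdot H^{n-1}=0$, and so $D\equiv0$. The lemma follows by duality. ∎

## 3. A resolved inverse flip

**Proposition 3.1.** *Let $W$ be a projective manifold of dimension $n\ge3$, let $\Gamma\subset W$ be a smooth rational curve, and let $e,a\ge2$ be coprime integers. Assume:*

- *(i) $\Gamma$ is the scheme-theoretic intersection of effective divisors $D_1,\dots,D_{n-1}$, with $D_1\cdot\Gamma=-e$ and $D_i\cdot\Gamma=-a$ for $i\ge2$;*
- *(ii) some divisor $B$ has $B\cdot\Gamma=1$;*
- *(iii) there is a morphism $\varphi:W\to Y$ onto a normal projective variety which contracts $\Gamma$ to a point and is an isomorphism elsewhere.*

*Then there are projective manifolds $U,X$ and birational morphisms $g:U\to W$ and $p:U\to X$ with the following property. For an ample $\mathbb R$-divisor $M$ on $X$, put $\beta=g_*p^*M$ and $w=-\beta\cdot\Gamma$. Then:*

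- *(a) $w\ge0$, and $\beta\cdot C>0$ for every irreducible curve $C\neq\Gamma$ in $W$;*
- *(b) $0\le g^*\beta-p^*M\le w\,g^*D_2$ as divisors.*

*Proof.* **Step 1. A neighbourhood of $\Gamma$ is toric.** This is a case of Grauert's linearization principle [Gr], which we prove directly.

By (i), $N_\Gamma^*=\mathcal O(e)\oplus\mathcal O(a)^{n-2}$. If a line bundle $\mathcal L$ on $W$ has nonnegative degree on $\Gamma$, then $H^1(\Gamma,\mathcal L\otimes S^jN_\Gamma^*)=0$ for all $j\geq0$. By the theorem on formal functions for $\varphi$, every section of $\mathcal L|_\Gamma$ extends to a neighbourhood of $\Gamma$. In particular,
$$\text{a line bundle of degree zero on $\Gamma$ is trivial near $\Gamma$.}\tag{3}$$

Extend a basis of $H^0(\Gamma,\mathcal O(B))$ to sections $x_0,x_1$ near $\Gamma$. By (3), the equation $y_i$ of $D_i$ is there a section of $\mathcal O((D_i\cdot\Gamma)B)$. Thus $(x_0,x_1,y_1,\dots,y_{n-1})$ defines a map from a neighbourhood of $\Gamma$ to the total space
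$$T^+=\operatorname{Tot}\big(\mathcal O_{\mathbb P^1}(-e)\oplus\mathcal O_{\mathbb P^1}(-a)^{n-2}\big).$$
It maps $\Gamma$ isomorphically onto the zero section, and by (i) its differential is invertible along $\Gamma$. So it is a biholomorphism between neighbourhoods of these curves.

**Step 2. The fans.** We use standard toric geometry [CLS]. Let $u_0,v_1,\dots,v_{n-1}$ be a basis of $\mathbb Z^n$, and put
$$v=v_2+\dots+v_{n-1},\qquad u=ev_1+av,\qquad u_1=u-u_0.$$
The fan $\Sigma^+$ of $T^+$ has maximal cones $\langle u_j,v_1,\dots,v_{n-1}\rangle$ for $j=0,1$. Write $D_\xi$ for the toric divisor of a ray $\xi$. Then $D_{u_j}=\{x_j=0\}$ and $D_{v_i}=D_i$.

The support of $\Sigma^+$ is a strongly convex cone $\sigma$. Its proper faces are spanned by the sets of generators that omit at least one $u_j$ and at least one $v_i$. The morphism $T^+\to T_\sigma$ contracts the zero section to the fixed point. Hence $Y$ near $\varphi(\Gamma)$ is identified with $T_\sigma$ near that point.

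Let $\Sigma^-$ be the other triangulation of $\sigma$. Its maximal cones are spanned by $u_0,u_1$ and all but one of the $v_i$. It is projective over $T_\sigma$, since the piecewise linear function with value $-1$ at each $u_j$ and $0$ at each $v_i$ is strictly convex on it.

We resolve $\Sigma^-$ by Euclid's algorithm in the lattice $\Lambda=\mathbb Zv_1\oplus\mathbb Zv$. Start with the basis $(\rho,\rho')=(v_1,v)$. At each stage write $u=c\rho+c'\rho'$, with $c,c'$ positive and coprime. If $c<c'$, replace $\rho$ by $\rho+\rho'$. If $c>c'$, replace $\rho'$ by $\rho+\rho'$. Stop when $u=\rho+\rho'$.

Denote the successive values by $v_1=\rho_0,\dots,\rho_r$ and $v=\rho'_0,\dots,\rho'_{r'}$. Since $e,a\ge2$, we have $r,r'\ge1$. The following properties, and their primed versions, are immediate from the algorithm.

- $\rho_{i+1}$ is interior to $\langle\rho_i,u\rangle$.
- $(\rho_i,\rho_{i+1})$ and $(\rho_r,u)$ are bases of $\Lambda$.

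Put $R=\{\rho_1,\dots,\rho_r,\rho_1',\dots,\rho'_{r'},u\}$. The algorithm also gives
$$\xi\in R\ \Longrightarrow\ \xi=bv_1+b'v\quad\text{with }1\le b\le e,\ \ 1\le b'\le a.\tag{4}$$

Let $\Sigma$ be obtained from $\Sigma^-$ by star subdivision at $\rho_1,\dots,\rho_r,\rho'_1,\dots,\rho'_{r'}$, in this order. Let $\hat v$ stand for the list $v_2,\dots,v_{n-1}$ with any one member omitted. The maximal cones of $\Sigma$ are, for $j=0,1$,
$$
\begin{gathered}
\langle u_j,\rho_i,\rho_{i+1},\hat v\rangle\ \ (0\le i<r),\qquad \langle u_0,u_1,\rho_r,\hat v\rangle,\\
\langle u_j,\rho_1',v_2,\dots,v_{n-1}\rangle,\qquad
\langle u_j,\rho'_i,\rho'_{i+1},\hat v\rangle\ \ (1\le i<r'),\qquad \langle u_0,u_1,\rho'_{r'},\hat v\rangle .
\end{gathered}
$$
In each case the $n$ generators span a lattice containing $\Lambda$, one $u_j$, and $\hat v$. That lattice is $\mathbb Z^n$. So $\Sigma$ is smooth, and it is projective over $T_\sigma$.

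Let $\widehat\Sigma$ be the star subdivision of $\Sigma$ at $u=u_0+u_1$. This is the blow-up of a smooth centre of codimension two. Each cone of $\widehat\Sigma$ has at most one $u_j$ among its generators, and its other generators lie in $\langle v_1,\dots,v_{n-1}\rangle$. Therefore $\widehat\Sigma$ also refines $\Sigma^+$.

**Step 3. Gluing.** None of these subdivisions changes the boundary of $\sigma$. So all the toric varieties above are isomorphic over the complement of the fixed point of $T_\sigma$. Replace the neighbourhood of $\Gamma$ in $W$ by the corresponding open subset of $T_\Sigma$, respectively $T_{\widehat\Sigma}$. We get compact complex manifolds $X$, respectively $U$, with maps $X\to Y$, $p:U\to X$ and $g:U\to W$. The $g$-exceptional divisors are the compact divisors $D_\xi$ with $\xi\in R$.

Choose an invariant divisor on $T_\Sigma$ that is ample over $T_\sigma$. Since $u_1,v_1,\dots,v_{n-1}$ is a lattice basis, we may take it to be a combination of $D_{u_0}$ and compact divisors. Near the exceptional fibre, $D_{u_0}$ is linearly equivalent to the strict transform of $B$ modulo these compact divisors. Hence there is a global divisor on $X$ that is ample over $Y$. As $Y$ is projective, so is $X$, and so is its blow-up $U$.

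**Step 4. The estimate.** Let $M$ be ample on $X$. The divisor $\Delta=g^*\beta-p^*M$ is $g$-exceptional, and it is unchanged if we add a principal $\mathbb R$-divisor to $M$. By (3), we may therefore assume that near $\Gamma$
$$\beta=-\tfrac w2(D_{u_0}+D_{u_1}).$$
Near the exceptional fibre of $X\to Y$ we then have $M=\sum\psi(\xi)D_\xi$, summed over the rays of $\Sigma$, where
$$\psi(v_i)=0,\qquad\psi(u_0)=\psi(u_1)=-w/2 .$$

Extend $\psi$ linearly on each cone of $\Sigma$. Since $M$ is positive on the compact invariant curves, $\psi$ is convex on $\sigma$, and hence subadditive. In particular $\psi\le0$ on $\langle v_1,\dots,v_{n-1}\rangle$. Since $\langle u_0,u_1\rangle$ is a cone of $\Sigma$, we have $\psi(u)=-w$. For $\xi\in R$, both $\xi$ and $u-\xi$ lie in $\langle v_1,\dots,v_{n-1}\rangle$ by (4). Thus
$$-w=\psi(u)\le\psi(\xi)+\psi(u-\xi)\le\psi(\xi)\le0 .$$

This shows $w\ge0$. Along $D_\xi$ with $\xi\in R$, the divisor $g^*\beta$ has coefficient $0$ and $p^*M$ has coefficient $\psi(\xi)$. So $\Delta$ has coefficient in $[0,w]$. By (4), $g^*D_2$ has coefficient $b'\ge1$ along $D_\xi$. This proves (b).

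Finally, let $C\ne\Gamma$ be an irreducible curve. Its strict transform $\widetilde C\subset U$ is not contained in $\operatorname{Supp}\Delta$ and is not contracted by $p$. Hence $\beta\cdot C=(p^*M+\Delta)\cdot\widetilde C>0$. ∎

## 4. Proof of Theorem B

**Step 1. Reductions.** We may replace $V$ by a smooth blow-up and $A$ by its pullback. We may also rescale $A$. Since $A$ is big, for each $\delta'>0$ all classes $A'$ near $A$ satisfy $(1-\delta')A\preceq A'\preceq(1+\delta')A$. So, after decreasing $\delta$, we may perturb $A$ slightly.

Compose a very free curve with a double cover of $\mathbb P^1$ and deform it to an embedding. All summands of its normal bundle then have degree at least $2$. Blow up one point of this curve. The strict transform is still very free, and it meets the exceptional divisor once. We may thus assume that $V$ has a smooth very free rational curve $\Gamma$ and a divisor $B$ with $B\cdot\Gamma=1$. Put $\nu=\deg N_{\Gamma/V}>0$.

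Choose an ample integral divisor $A_0$ whose ray is close to that of $A$, and replace $A$ by $k\nu A_0+B$ with $k\gg0$. Now $A$ is very ample, and
$$h:=A\cdot\Gamma\quad\text{is coprime to }\nu .$$

By Lemma 2.1 there are irreducible curves $C_1,\dots,C_N$ whose classes span $N_1(V)$, with
$$[\Gamma]=\sum_j\tau_j[C_j],\qquad\tau_j>0.\tag{5}$$
After deforming $\Gamma$, we may assume that it is disjoint from all the $C_j$.

**Step 2. A surface and a residual curve.** Let $\mathcal I$ be the ideal of the reduced curve $\Gamma\cup\bigcup C_j$. Fix $d$ so large that $\mathcal I(dA)$ is globally generated and
$$e:=(n-2)dh-\nu\ge2 .$$
Then $\gcd(e,h)=1$. Let $S$ be the zero scheme of general sections $s_2,\dots,s_{n-1}$ of $\mathcal I(dA)$.

By Bertini's theorem, $S$ is a smooth surface away from the curve. Along the smooth part of the curve, the $ds_i$ are $n-2$ general sections of a globally generated bundle of rank $n-1$. Such sections become dependent only in codimension two, hence nowhere on a curve. So $S$ is a complete intersection surface with isolated singularities, smooth along $\Gamma$. In particular it is normal and irreducible. On $S$ we have $\Gamma^2=-e$.

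All these data are now fixed. Let $\ell>d$ be a large integer with $\ell\equiv d+1\pmod e$. Then $\ell A|_S-\Gamma$ is very ample on $S$. A general member $Z$ of its linear system is a smooth irreducible curve in the smooth locus of $S$. Since $\ell$ is large, there is $s_1\in H^0(V,\ell A)$ with
$$\operatorname{div}(s_1|_S)=Z+\Gamma .$$

Let $\pi:W\to V$ be the blow-up of $Z$, with exceptional divisor $E$, and put $D_i=\pi^*\operatorname{div}(s_i)-E$. These divisors are effective, and
$$D_1\sim\ell\pi^*A-E,\qquad D_i\sim d\pi^*A-E\quad(i\ge2).$$

Near a point of $Z$, write $Z=\{z=s_2=\dots=s_{n-1}=0\}$. The intersection $D_2\cap\dots\cap D_{n-1}$ lies in the chart where $E=\{z=0\}$, and there $D_i=\{s_i/z=0\}$. So this intersection is the strict transform of $S$, which we identify with $S$. Moreover
$$E|_S=Z,\qquad D_1|_S=\Gamma.\tag{6}$$

Thus $\Gamma\subset W$ is the scheme-theoretic intersection of $D_1,\dots,D_{n-1}$. From $E\cdot\Gamma=\ell h+e$ we get
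$$D_1\cdot\Gamma=-e,\qquad D_i\cdot\Gamma=-a\quad(i\ge2),\qquad a:=e+(\ell-d)h .$$
Since $a\equiv h\pmod e$, the integers $e$ and $a$ are coprime. Hypotheses (i) and (ii) of Proposition 3.1 therefore hold.

**Step 3. Contracting $\Gamma$.** The divisor $D_1$ and the linear systems $D_i+\pi^*|(\ell-d)A|$, $i\geq2$, show that $\mathcal I_\Gamma(D_1)$ is globally generated. Put
$$L=hD_1+e\pi^*A .$$
Then $L\cdot\Gamma=0$, and $|L|$ has no base point outside $\Gamma$. Every other irreducible curve $C$ has $L\cdot C>0$. Indeed, both summands are nonnegative on $C$, and if $\pi^*A\cdot C=0$ then $D_1\cdot C=-E\cdot C>0$.

We show that $L$ is semiample. Let $b:\widehat W\to W$ be the blow-up of $\Gamma$, with exceptional divisor $G$. Then $b^*D_1-G$ is nef. For small rational $\eta>0$, the class $e\pi^*A+\eta D_1$ is ample on $W$, and
$$L=(h-\eta)D_1+(e\pi^*A+\eta D_1).$$
Hence $b^*L-tG$ is ample for some rational $t>0$. For large divisible $j$, Serre vanishing gives $H^1(\widehat W,jb^*L-jtG)=0$. Also, for $i\ge0$,
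$$H^1\big(G,(jb^*L-iG)|_G\big)=H^1(\Gamma,S^iN^*_{\Gamma/W})=0 .$$
Descending induction on $i$ gives $H^1(\widehat W,jb^*L-G)=0$. So the nowhere vanishing section of $jL|_\Gamma$ extends to $W$, and $|jL|$ is base point free. The Stein factorization of its morphism satisfies hypothesis (iii).

**Step 4. The Kähler cone.** Take $U,X,g,p$ from Proposition 3.1, and put $q=\pi\circ g$. Let $\omega$ be a Kähler class on $X$, represented by an ample $\mathbb R$-divisor, and let $\beta,w$ be as in the proposition. Since $Z$ is irreducible, we can write
$$\beta\equiv\pi^*\gamma+\varepsilon D_1,\qquad\gamma\in N^1(V),\quad\varepsilon\in\mathbb R.$$
Applying (a) to a line in a fibre of $E\to Z$ gives $\varepsilon>0$. Rescale $\omega$ so that $\varepsilon=1$.

The curves $C_j\subset S$ are disjoint from $\Gamma$, so $D_1\cdot C_j=0$ by (6). Thus (a) gives
$$\gamma\cdot C_j>0\quad\text{for all }j,\qquad w=e-\gamma\cdot\Gamma\ge0 .$$
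By (5), it follows that $0\le w\le e$ and $0<\gamma\cdot C_j\le e/\tau_j$. The $C_j$ span $N_1(V)$, so $\gamma$ lies in a bounded set **independent of $\ell$ and $\omega$**. Hence $-cA\preceq\gamma\preceq cA$ for a constant $c$ independent of $\ell$ and $\omega$.

With $\Delta=g^*\beta-p^*\omega$, we have
$$p^*\omega\equiv q^*(\ell A+\gamma)-(g^*E+\Delta).$$
By (b),
$$0\le g^*E+\Delta\le e\,g^*(E+D_2)\sim ed\,q^*A .$$
Therefore
$$(\ell-c-ed)\,q^*A\ \preceq\ p^*\omega\ \preceq\ (\ell+c)\,q^*A .$$
Choose $\ell\ge(c+ed)/\delta$ and divide by $\ell$. ∎

**Example.** Let $S\subset\mathbb P^3$ be a smooth quartic containing skew lines $\Gamma$ and $C_1$. Let $Z$ be residual to $\Gamma$ in the intersection of $S$ with a general surface of large odd degree $\ell$ through $\Gamma$. Then $e=2$ and $a=\ell-2$. Every Kähler class on $X$ is sent to a positive multiple of $(\ell+\gamma)H-E$ with $0<\gamma\le2$, where $H$ is the hyperplane class.

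## 5. One polarization for which the cotangent bundle is positive

**Proposition 5.1.** *Let $V_0$ be a projective manifold of dimension $n\ge3$, let $H$ be very ample, and let $\lambda\ge3$ be an integer. There are a blow-up $\pi:V\to V_0$ along a smooth centre and an ample class $A$ on $V$ such that*
$$c_1(Q)\cdot A^{n-1}\ge(\lambda-2)\operatorname{rk}Q\;\,\pi^*H\cdot A^{n-1}$$
*for every torsion-free quotient $Q$ of $\Omega_V$.*

*Proof.* **The centre.** Let $C$ be a smooth complete intersection of $n-1$ members of $|dH|$. Take $d\ge n\lambda$ so large that $\deg(K_C+2H)\ge\lambda H\cdot C$.

The bundle $\Omega_{V_0}(2H)$ is globally generated. Choose general sections $\alpha_1,\dots,\alpha_n$. They vanish nowhere on $C$ and form a basis at a general point of $C$. Their images in $H^0(C,K_C+2H)$ have simple zeros and pairwise disjoint zero sets. Choose a set $\Pi_i$ of $\lambda H\cdot C$ zeros of the image of $\alpha_i$, and put $\Pi=\bigcup\Pi_i$.

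For $x\in\Pi_i$, the hyperplane $\ker\alpha_i(x)$ contains $T_xC$. Choose a complement $P_x$, so that
$$\ker\alpha_i(x)=T_xC\oplus P_x .$$
Let $k>n\lambda$ be large. Take two general members of $|kH|$ that pass through each $x\in\Pi$ and are tangent to $P_x$ there. These conditions define a finite subscheme, whose ideal twisted by $kH$ is globally generated. By Bertini's theorem, the two members cut out a smooth connected $Z$ of codimension two, with $T_xZ=P_x$ and with $Z\cap C=\Pi$ as schemes.

Let $\pi:V\to V_0$ be the blow-up of $Z$. Write $E$ for the exceptional divisor and $\widetilde C\cong C$ for the strict transform of $C$. We omit $\pi^*$ on divisor classes.

**The polarization.** The class $F=kH-E$ is the fibre class of a morphism $V\to\mathbb P^1$, and $V$ embeds in $V_0\times\mathbb P^1$. So $A=H+tF$ is ample for every $t>0$. Using $F^2=0$, we find for $D\in N^1(V_0)$:
$$
\begin{aligned}
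D\cdot A^{n-1}&=(1+(n-1)tk)\,D\cdot H^{n-1}, & F\cdot A^{n-1}&=kH^n,\\
D\cdot\widetilde C&=d^{n-1}D\cdot H^{n-1}, & F\cdot\widetilde C&=d^{n-1}(k-n\lambda)H^n .
\end{aligned}
$$
Choose $t>0$ with $1+(n-1)tk=k/(k-n\lambda)$. Then $A^{n-1}$ is a positive multiple of $[\widetilde C]$. It remains to show that
$$c_1(Q)\cdot\widetilde C\ge s(\lambda-2)H\cdot C,\qquad s=\operatorname{rk}Q.\tag{7}$$

**The estimate.** At the point of $\widetilde C$ over $x\in\Pi_i$, the image of $d\pi$ is $T_xC\oplus P_x$. So $\pi^*\alpha_i$ vanishes there. We obtain a generically surjective map
$$\bigoplus_{i=1}^n\mathcal O_C(\Pi_i-2H)\longrightarrow\Omega_V|_{\widetilde C},$$
in which every summand has degree $(\lambda-2)H\cdot C$. The inclusion $\pi^*T_{V_0}(-E)\subset T_V$ gives a generically surjective map
$$\mathcal O_C(dH-\Pi)^{n-1}=N_C(-\Pi)\longrightarrow N_{\widetilde C},$$
in which every summand has degree $(d-n\lambda)H\cdot C\ge0$.

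The quotient $Q$ gives a nonzero map $\bigwedge^s\Omega_V\to\det Q$. Let $j\ge0$ be its order of vanishing along $\widetilde C$. Its leading term is a nonzero map
$$S^jN_{\widetilde C}\otimes\textstyle\bigwedge^s\Omega_V|_{\widetilde C}\longrightarrow\det Q|_{\widetilde C}.$$
The source is generically spanned by line bundles of degree at least $s(\lambda-2)H\cdot C$. One of them maps nontrivially to $\det Q|_{\widetilde C}$. This proves (7). ∎

## 6. Proof of inequality (1)

Apply Proposition 5.1 to $V_0$ with $\lambda\ge\kappa+3$, obtaining $V$ and $A$. We again write $H$ for its pullbacks. Fix an ample divisor $P$ on $V$ such that $\Omega_V(P)$ is globally generated. Put $\delta_\pm=(1\pm\delta)^{n-1}$, and choose $\delta>0$ so small that
$$
\delta_-(\lambda-2)\,H\cdot A^{n-1}-(\delta_+-\delta_-)\,P\cdot A^{n-1}\ \ge\ \kappa\,\delta_+\,H\cdot A^{n-1}.\tag{8}
$$
Let $X\xleftarrow{p}U\xrightarrow{q}V$ be given by Theorem B.

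Let $\omega_1,\dots,\omega_{n-1}$ be Kähler classes on $X$. Inequality (1) is homogeneous in each of them. So we may assume that the nef classes $\theta_i=p^*\omega_i$ satisfy
$$(1-\delta)q^*A\preceq\theta_i\preceq(1+\delta)q^*A .$$
These relations persist when $U$ is replaced by a higher smooth model.

Let $Q$ be a torsion-free quotient of $\Omega_X$ of rank $s>0$. Its generic fibre determines torsion-free quotients $Q_U$ of $\Omega_U$ and $Q_V$ of $\Omega_V$, and $p_*c_1(Q_U)=c_1(Q)$.

The image of
$$\textstyle\bigwedge^sH^0(V,\Omega_V(P))\longrightarrow H^0(V,\det Q_V+sP)$$
is a linear system with no fixed component, because $Q_V$ is locally free in codimension one. Replace $U$ by a model that resolves this system, and let $M$ be its moving part on $U$. Then $M$ is nef and $q_*M=c_1(Q_V)+sP$.

Differential forms pull back to regular forms. So the same rational map is defined by sections of $\det Q_U+s\,q^*P$, and therefore
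$$M\preceq c_1(Q_U)+s\,q^*P .$$
Using (2), Proposition 5.1 and (8), we get
$$
\begin{aligned}
c_1(Q)\cdot\omega_1\cdots\omega_{n-1}
&=c_1(Q_U)\cdot\theta_1\cdots\theta_{n-1}\\
&\ge(M-s\,q^*P)\cdot\theta_1\cdots\theta_{n-1}\\
&\ge\delta_-\,(c_1(Q_V)+sP)\cdot A^{n-1}-s\,\delta_+\,P\cdot A^{n-1}\\
&\ge s\kappa\,\delta_+\,H\cdot A^{n-1}\\
&\ge s\kappa\;H\cdot\theta_1\cdots\theta_{n-1}.
\end{aligned}
$$
The Khovanskii–Teissier inequality [La, Theorem 1.6.1] gives
$$H\cdot\theta_1\cdots\theta_{n-1}\ge(H^n)^{1/n}\prod_i(\omega_i^n)^{1/n}.$$
Since $H^n\ge1$, this proves (1). ∎

## 7. Curvature

### Proof of Theorem C

The pointwise use of Berger's averaging formula is as in [Ya1, Ma1, ZZ]. The integration by parts along leaves is in the spirit of Walczak's formula [Wa]. See also the integral inequality in [ZZ].

**Step 1. Foliations.** Let $\mathcal F\subset T_M$ be a saturated subsheaf closed under the Lie bracket, of rank $f$ and corank $k=m-f>0$. Put $Q=T_M/\mathcal F$. Then $\mathcal F$ is a subbundle on an open set $M^\circ$ whose complement is analytic of codimension at least two.

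On $M^\circ$, let $\Theta$ be the curvature form of $\det Q$ for the quotient metric. Take local first integrals $t_1,\dots,t_k$ with independent differentials, and set
$$\tau=dt_1\wedge\dots\wedge dt_k,\qquad u=\log|\tau|^2 .$$
Then $\Theta=i\partial\bar\partial u$.

Let $e_1,\dots,e_k$ be a unitary frame of $\mathcal F^\perp$. Curvature increases in quotient bundles, so
$$\operatorname{tr}_{\mathcal F^\perp}\Theta\ \ge\ S^\perp:=\sum_{a,b\le k}R(e_a,\bar e_a,e_b,\bar e_b).\tag{9}$$
By Berger's formula, $S^\perp$ is $k(k+1)/2$ times the average of HSC over the unit sphere of $\mathcal F^\perp$. Hence $S^\perp\ge0$.

We next control the trace along $\mathcal F$, assuming $f>0$. A change of first integrals multiplies $\tau$ by a function of $t_1,\dots,t_k$. So the form
$$\Phi=e^{-u}\,i^{k^2}\tau\wedge\bar\tau\wedge\frac{\omega^{f-1}}{(f-1)!},$$
the form $\bar\partial u\wedge\Phi$, and the leafwise derivative $\partial_{\mathcal F}u$ are globally defined on $M^\circ$. Since $d\omega=0$, we have $d\Phi=-du\wedge\Phi$. For any $(1,1)$-form $\zeta$ we have $\zeta\wedge\Phi=(\operatorname{tr}_{\mathcal F}\zeta)\,dV$.

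Let $\chi$ be a real function with compact support in $M^\circ$. Stokes' theorem for $\chi^2\,i\bar\partial u\wedge\Phi$ gives
$$
\int\chi^2\operatorname{tr}_{\mathcal F}\Theta
=\int\Big(\chi^2|\partial_{\mathcal F}u|^2-2\chi\operatorname{Re}\langle\partial_{\mathcal F}\chi,\partial_{\mathcal F}u\rangle\Big)
\ge-\int|\partial\chi|^2 .
$$
Adding (9), we obtain the following inequality, which also holds when $f=0$:
$$\int\chi^2\operatorname{tr}_\omega\Theta\ \ge\ \int\chi^2S^\perp-\int|\partial\chi|^2.\tag{10}$$

Fix a smooth metric on $\det Q$ over $M$, with curvature $\Theta_0$. Let $\sigma\in H^0(M,\Omega^k_M\otimes\det Q)$ be the section defining $\mathcal F$. Then $\Theta=\Theta_0+i\partial\bar\partial\log|\sigma|^2$ on $M^\circ$. The function $\log|\sigma|^2$ is quasi-plurisubharmonic. So the right side is a current on $M$ in the class $2\pi c_1(Q)$, whose trace is bounded below by a constant $-C$. For $0\le\chi\le1$ it follows that
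$$\int\chi^2\operatorname{tr}_\omega\Theta\ \le\ \frac{2\pi}{(m-1)!}\,c_1(Q)\cdot[\omega]^{m-1}+C\int(1-\chi^2).$$

The $r$-neighbourhood of $M\setminus M^\circ$ has volume $O(r^4)$. So there are cut-off functions with $\chi\to1$ almost everywhere and $\int|\partial\chi|^2\to0$. Passing to the limit in (10) gives
$$\frac{2\pi}{(m-1)!}\,c_1(T_M/\mathcal F)\cdot[\omega]^{m-1}\ \ge\ \int_{M^\circ}S^\perp\,dV\ \ge\ 0.\tag{11}$$
The last inequality is strict if HSC is positive in all directions at some point.

**Step 2. Arbitrary quotients.** We use Miyaoka's integrability argument [Mi]. Slopes are taken with respect to $[\omega]$. If $\mu_{\min}(T_M)>0$, there is nothing to prove. Otherwise let $\mathcal F\subsetneq T_M$ be the part of the Harder–Narasimhan filtration with positive slopes, possibly zero.

Tensor products of semistable sheaves are semistable modulo torsion; in the Kähler case this follows from [BS]. So all Harder–Narasimhan slopes of $\bigwedge^2\mathcal F$ modulo torsion are positive, while those of $T_M/\mathcal F$ are at most zero. The $\mathcal O_M$-linear bracket map $\bigwedge^2\mathcal F\to T_M/\mathcal F$ therefore vanishes, and Step 1 applies.

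By (11), all Harder–Narasimhan slopes of $T_M/\mathcal F$ are zero, so $\mu_{\min}(T_M)=0$. If HSC is positive in all directions at some point, (11) excludes this case. ∎

### End of the proof of Theorem A

By (1), all Harder–Narasimhan slopes of $\Omega_X$ are positive for every polarization $(H_1,\dots,H_{n-1})$. By the Mehta–Ramanathan restriction theorem [MR], the same holds on a general complete intersection curve of suitable high degrees. So $\Omega_X$ is ample on that curve [La, Theorem 6.4.15], and so is its determinant. This is assertion 1.

The total scalar curvature of a Kähler metric in the class $\omega$ is a positive multiple of $-K_X\cdot\omega^{n-1}$. So (1) with $Q=\Omega_X$ gives assertion 2.

For assertion 3, let $Y$ be a compact connected Kähler manifold of dimension $r\ge0$. Since $H^1(X,\mathbb R)=0$, every Kähler class on $X\times Y$ is a sum $\omega_X+\omega_Y$ of Kähler classes pulled back from the factors. The quotient $\operatorname{pr}_X^*T_X$ of $T_{X\times Y}$ has degree
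$$-\binom{n+r-1}{r}\,(K_X\cdot\omega_X^{n-1})\,(\omega_Y^{r})<0 .$$
By Theorem C, no Kähler metric on $X\times Y$ has $\mathrm{HSC}\ge0$. ∎
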